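\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\Haus}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title[Nonlocal minimal surfaces with measurable kernels]{Partial regularity and a Harnack inequality for nonlocal minimal surfaces with measurable kernels:\\ De~Giorgi's method for pairs of sets}
\author{Claude}
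\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider almost minimizers of a nonlocal perimeter in $\R^n$ whose kernel is even, comparable to $|z|^{-n-s}$, and otherwise only measurable. We prove that their boundaries are of class $C^{1,\alpha}$ outside a closed set, which is empty for $n=2$ and has Hausdorff dimension less than $n-2-s$ for $n\ge3$. Neither a linearized equation nor a monotonicity formula is available here. We replace them with a Harnack inequality for the distance between two nested minimizers, which holds across singular points. It follows from a version for pairs of sets of the improved Caccioppoli inequality that defines M.~Cozzi's fractional De~Giorgi classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper develops a regularity theory for sets that minimize a nonlocal perimeter with a rough kernel. We start with an informal account of the problem.

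\subsection{Overview of the results}

Let $n\ge2$ and $s\in(0,1)$. Given an even measurable kernel $K$ comparable to $|z|^{-n-s}$, consider a set $E\subset\R^n$ that minimizes
\begin{equation}\label{energy}
\int_E\int_{\R^n\setminus E}K(x-y)\,dy\,dx
\end{equation}
with respect to local perturbations. For $K(z)=|z|^{-n-s}$, the boundary of $E$ is a nonlocal minimal surface in the sense of L.~Caffarelli, J.-M.~Roquejoffre and O.~Savin \cite{CRS10}. They proved that it is a $C^{1,\alpha}$ hypersurface away from a small singular set. We ask whether this depends on the special form of the kernel:
$$
\mbox{\itshape Is $\partial E$ of class $C^{1,\alpha}$ outside a small set when $K$ is only measurable?}
$$

Both main tools of \cite{CRS10} are lost in this generality. Flat boundaries are studied there by linearization, and the linearized operator involves the restriction of $K$ to a hyperplane, which is now meaningless. The singular set is estimated by means of a monotonicity formula, which comes from the extension problem for the fractional Laplacian.

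We show that the answer is nevertheless positive. The singular set is empty in the plane, and has dimension less than $n-2-s$ when $n\ge3$. The main step is a Harnack inequality: if $E\subset F$ are two minimizers, then the distance between their boundaries controls the volume of $F\setminus E$, up to a tail term. No regularity of the boundaries is required. This inequality appears to be new for the standard kernel as well.

\subsection{Earlier work and applications}

For the standard kernel, the theory of \cite{CRS10} was extended to almost minimizers by M.~C.~Caputo and N.~Guillen \cite{CG10}. O.~Savin and E.~Valdinoci \cite{SV13} excluded singularities in the plane. Together with the monotonicity formula, this bounds the dimension of the singular set by $n-3$, which for that particular kernel is better than our estimate.

Anisotropic fractional perimeters, in which $K=\|\cdot\|^{-n-s}$ for an arbitrary norm, were introduced by M.~Ludwig \cite{Lud14}. More general kernels are considered in \cite{CN18,Cab20,Pag20}. The work closest to ours is that of E.~Cinti, J.~Serra and E.~Valdinoci \cite{CSV19}. Assuming bounds on two derivatives of $K$, they proved perimeter estimates and, in low dimensions, quantitative flatness results. Much of their theory applies also to stable sets, which we do not treat. An improvement of flatness for phase transitions with kernels given by regular norms is proved in \cite{DSeV20}. As far as we know, for measurable kernels it has been open whether a minimizer must have any regular boundary point, even in the plane. Our bound on the singular set is a nonlocal counterpart of the theorem of R.~Schoen, L.~Simon and F.~Almgren \cite{SSA77} for smooth elliptic integrands, which formally corresponds to $s=1$.

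Two results for the standard kernel precede our Harnack inequality. X.~Cabr\'e and M.~Cozzi \cite{CC19} proved a weak Harnack inequality for linear equations on nonlocal minimal surfaces, in the spirit of \cite{BG72}. S.~Dipierro, O.~Savin and E.~Valdinoci \cite{DSaV23} proved that two different nested minimizers cannot touch, even at singular points, as in L.~Simon's theorem \cite{Sim87}. Theorem~\ref{harthm} makes the latter statement quantitative and extends it to all of Ludwig's kernels, among others.

Our results allow an error proportional to volume. They therefore cover minimizers of \eqref{energy} plus $\int_Eg$, for any bounded $g$. They also cover isoperimetric sets when $K$ is homogeneous. Indeed, let $P$ denote the energy \eqref{energy} and let $E$ minimize $P$ among the sets of its volume. By scaling, every set $G$ of finite measure satisfies
$$
P(G)\ge P(E)\left(\frac{|G|}{|E|}\right)^{\frac{n-s}{n}}\ge P(E)-\frac{P(E)}{|E|}\,|E\triangle G|.
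$$
In particular, the planar solutions of Ludwig's isoperimetric problem have $C^{1,\alpha}$ boundary for every norm, crystalline ones included.

\subsection{Outline of the argument}

We take our main idea from Cozzi \cite{Coz17}, who in turn builds on \cite{CCV11}. The Caccioppoli inequality for a nonlocal problem of order $2\mu$ in $\R^m$ controls not only a seminorm, but also the interaction
\begin{equation}\label{good}
\iint\frac{(w(x)-k)_-\,(w(y)-k)_+}{|x-y|^{m+2\mu}}\,dx\,dy
\end{equation}
between the regions below and above a level $k$. In \cite{Coz17} this term is obtained by comparing energies, with no use of an equation, and it replaces De~Giorgi's isoperimetric inequality. In Euclidean space there are fractional versions of that inequality \cite{Coz17,CSP26}. None is at our disposal on an unknown and possibly singular surface.

We look for the analogue of \eqref{good} for the gap between two minimizers $E\subset F$. Let $d$ be the distance from $E$. If $\partial F$ were the normal graph of a small function $w$ over $\partial E$, the sets $\{d<k\}\setminus F$ and $F\setminus\{d<k\}$ would have thickness $(w-k)_-$ and $(w-k)_+$. Their interaction through $K$ thus corresponds to \eqref{good}, with $m=n-1$ and $2\mu=1+s$.

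To estimate this interaction, we sweep $\{d<k\}$ with translates of $E$. We remove a piece from each translate and add all the pieces to $F$. The minimality of the sets involved then gives an exact inequality, valid for any kernel. The cancellation behind it is a discrete form of the calibration by foliations of \cite{Cab20} (see also \cite{Pag20}). Interactions between set differences are also central in \cite{SV13,CSV19}, where they are controlled by deforming the domain, and hence by differentiating $K$.

We use the resulting Caccioppoli inequality three times. With $F=E$, it bounds the volume of thin layers around $\partial E$. For general $F$, it drives a De~Giorgi iteration that gives the Harnack inequality. With $F=E$ again, it counts the balls in which $\partial E$ is not flat.

To pass from the Harnack inequality to $C^{1,\alpha}$ estimates, we follow the compactness scheme of \cite{CRS10}. The limit function solves no equation that we can identify. However, comparing $E$ with its horizontal translates yields H\"older estimates for the increments of the limit. A Liouville theorem follows, as in the theory of fully nonlinear equations \cite[Section~5.3]{CC95}, \cite{Ser15}.

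\section{The setting and the statements of the main results}\label{mainsec}

Fix $n\ge2$, $s\in(0,1)$ and $\Lambda\ge1$. Throughout the paper, $K$ is a measurable function such that
\begin{equation}\label{Kell}
K(z)=K(-z)\quad\mbox{and}\quad\frac{1}{\Lambda|z|^{n+s}}\le K(z)\le\frac{\Lambda}{|z|^{n+s}}\quad\mbox{for a.e. }z\in\R^n.
\end{equation}
A constant is \emph{universal} if it depends only on $n$, $s$ and $\Lambda$. For measurable sets we write $E^c:=\R^n\setminus E$ and
$$
L(A,B):=\int_A\int_BK(x-y)\,dy\,dx,\qquad\Per_K(E;U):=L(E\cap U,E^c)+L(E\setminus U,U\setminus E).
$$

\begin{definition}\label{mindef}
Let $\Omega\subseteq\R^n$ be open and $\kappa\ge0$. A measurable set $E\subseteq\R^n$ is a \emph{$\kappa$-minimizer} in $\Omega$ if, for every ball $B\Subset\Omega$, we have $\Per_K(E;B)<+\infty$ and
$$
\Per_K(E;B)\le\Per_K(G;B)+\kappa|E\triangle G|\quad\mbox{whenever }E\triangle G\subseteq B.
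$$
A \emph{minimizer} is a $0$-minimizer.
\end{definition}

We always modify $E$ on a null set so that the closures of $E$ and $E^c$ are the essential supports of $\chi_E$ and $\chi_{E^c}$. For instance, one may replace $E$ with its set of points of density one. For a unit vector $\nu$ we put $\Pi_\nu:=\{x\cdot\nu<0\}$, and $\Pi:=\Pi_{e_n}$.

Here is our main result.

\begin{theorem}[\bfseries Partial regularity]\label{mainthm}
There are universal constants $\alpha\in(0,s)$ and $\sigma\in(0,1-s)$ with the following property. If $E$ is a $\kappa$-minimizer in $\Omega$, then $\partial E\cap\Omega$ is a $C^{1,\alpha}$ hypersurface outside a relatively closed set $\Sigma$, and
$$
\Sigma=\varnothing\quad\mbox{if }n=2,\qquad\Haus^{n-2-s-\sigma}(\Sigma)=0\quad\mbox{if }n\ge3.
$$
\end{theorem}

Regular points are detected by the following criterion, in which $B'_r$ denotes a ball of $\R^{n-1}$.

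\begin{theorem}[\bfseries Regularity of flat boundaries]\label{flatthm}
There are universal constants $\delta_0\in(0,1/4)$ and $C$ with the following property. Let $E$ be a $1$-minimizer in $B_2$ such that
\begin{equation}\label{flat}
(E\triangle\Pi)\cap B_2\subseteq\{|x_n|\le\delta_0\}.
\end{equation}
Then, in $B'_{1/2}\times(-1/2,1/2)$, the set $\partial E$ is the graph of a function $\varphi$ with $\|\varphi\|_{C^{1,\alpha}(B'_{1/2})}\le C$.
\end{theorem}

Both theorems assume only \eqref{Kell}. So does the Harnack inequality, but it takes a stronger form when
\begin{equation}\label{KBV}
\int_{|z|>r}|K(z+v)-K(z)|\,dz\le\frac{\Lambda|v|}{r^{1+s}}\quad\mbox{for all }r>0\mbox{ and }|v|\le\frac r2.
\end{equation}
A condition of this type appears in \cite{CS09}. It allows jump discontinuities, and it holds for $K=\|\cdot\|^{-n-s}$ with any norm and a suitable $\Lambda$.

\begin{theorem}[\bfseries Harnack inequality]\label{harthm}
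Let $E$ and $F$ be $\kappa$-minimizers in $B_R(x_0)$. Let $0<r\le R/16$ and suppose that $|(E\setminus F)\cap B_{4r}(x_0)|=0$. Then
\begin{equation}\label{harnack}
\int_{F\setminus E}\frac{dy}{(r+|y-x_0|)^{n+s}}\le C\left[\frac{\dist\big(E,B_{r/2}(x_0)\setminus F\big)}{r^{1+s}}+\int_{E\setminus F}\frac{dy}{|y-x_0|^{n+s}}+\kappa+\frac1{R^s}\right],
\end{equation}
with $C$ universal. If $K$ satisfies \eqref{KBV}, the term $R^{-s}$ can be omitted.
\end{theorem}

The integral over $E\setminus F$ plays the role of the tail of the negative part in the Harnack inequality for functions. Two parallel half-spaces show that the linear dependence on the distance is optimal.

For exact minimizers, the method gives some further information.

\begin{corollary}\label{cor}
Let $E$ be a minimizer in $\Omega$. Assume that \eqref{KBV} holds or that $\Omega=\R^n$.
\begin{enumerate}
\item[(a)] If $B_{16r}(x_0)\subseteq\Omega$, the classical perimeter of $E$ in $B_r(x_0)$ is at most $Cr^{n-1}$, with $C$ universal.
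\item[(b)] If $F\supseteq E$ is a minimizer in $\Omega$ and $\partial E\cap\partial F\cap\Omega\neq\varnothing$, then $|F\setminus E|=0$.
\item[(c)] If $\Omega=\R^2$ and $\partial E\ne\varnothing$, then $E$ is a half-plane.
\end{enumerate}
\end{corollary}

Sections~\ref{notsec} and~\ref{auxsec} contain notation and preliminary facts. The Caccioppoli inequality is proved in Section~\ref{caccsec}, and Theorem~\ref{harthm} in Section~\ref{DGsec}. Theorems~\ref{flatthm} and~\ref{mainthm} are proved in Section~\ref{regsec}.

\section{Notation}\label{notsec}

Balls are open, and are centered at the origin when no center is shown. We write $x=(x',x_n)\in\R^{n-1}\times\R$. The letters $c$ and $C$ denote positive universal constants that may change from line to line. A set is \emph{$\theta$-separated} if its points are at mutual distance at least $\theta$. The distance from the empty set is $+\infty$.

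Given a nonempty set $E$, we always write
$$
d(x):=\dist(x,E).
$$
Since $|\nabla d|=1$ a.e.~in $\{d>0\}$, the set $\{d=a\}$ is null for every $a>0$. For $d(x)>0$ and $\theta>0$, we define the \emph{excess}
\begin{equation}\label{excess}
\ex(x,\theta):=\min_{|v|=d(x)}\Big|\big(B_\theta(x)\cap\{d<d(x)\}\big)\setminus(E+v)\Big|.
\end{equation}
It is continuous in $x$, and it vanishes when $E$ is a half-space.

Complements and translates of $\kappa$-minimizers are $\kappa$-minimizers for the same kernel. The dilated set $E/r$ is a $\kappa r^s$-minimizer for the kernel $r^{n+s}K(r\,\cdot)$. Conditions \eqref{Kell} and \eqref{KBV} are preserved by this change of kernel and by rotations. We use these invariances without further comment.

\section{Some preliminary results}\label{auxsec}

Let $E$ be a $\kappa$-minimizer in $\Omega$ and let $B\Subset\Omega$ be a ball. The competitors $E\setminus S$ and $E\cup S$ give
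\begin{align}
L(S,E^c)&\le L(S,E\setminus S)+\kappa|S|&&\mbox{for }S\subseteq B\cap E,\label{sub}\\
L(S,E)&\le L(S,E^c\setminus S)+\kappa|S|&&\mbox{for }S\subseteq B\setminus E.\label{super}
\end{align}
These inequalities and the finiteness of $\Per_K(E;B)$ are all that we use of Definition~\ref{mindef}.

Half-spaces satisfy them with $\kappa=0$, by the calibration argument of \cite{Cab20,Pag20}. Indeed, let $S\subset\Pi$ be bounded. The integral of $\sgn(y_n-x_n)K(x-y)\chi_{\{|x-y|>\delta\}}$ vanishes over $S\times\R^n$ and over $S\times S$, and hence over $S\times S^c$. The sign is positive on $S\times\Pi^c$, so \eqref{sub} follows as $\delta\to0$. The proof of \eqref{super} is symmetric.

The first lemma adapts the density estimates of \cite[Section~4]{CRS10}.

\begin{lemma}\label{denslem}
Let $E$ be a $\kappa$-minimizer in $B_{2r}(z)$, with $\kappa r^s\le2$.
\begin{enumerate}
\item[(a)] We have $L(E\cap B_{3r/2}(z),E^c)\le Cr^{n-s}$.
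\item[(b)] If $z\in\overline E$, then $|E\cap B_r(z)|\ge cr^n$. The same holds for $E^c$.
\item[(c)] There is a universal $c_1\in(0,1/8]$ such that, if $z\in\partial E$ and $0\le a<b\le c_1r$, then
$$
|\{a<d<b\}\cap B_r(z)|\ge c\,(b-a)\,r^{n-1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $z=0$ and $r=1$. For $\tau\le3/2$ and $S=E\cap B_\tau$, inequality \eqref{sub} gives
$$
L(S,S^c)\le2L(S,B_\tau^c)+2|S|\le C\int_S(\tau-|x|)^{-s}\,dx.
$$
This proves (a).

We also have $L(S,S^c)\ge c|S|^{1-s/n}$, because $S^c$ fills at least half of every ball of volume $2|S|$. Put $V(\tau):=|E\cap B_\tau|$. Averaging over $\tau\in(\tau_1,\tau_2)$, we get
$$
V(\tau_1)^{1-s/n}\le C(\tau_2-\tau_1)^{-s}V(\tau_2).
$$
Thus $V_i:=V(2^{-1}+2^{-i-1})$ satisfies $V_{i+1}\le(C2^{si}V_i)^{n/(n-s)}$. If $V(1)$ is smaller than a universal constant, then $V_i\to0$ and $V(1/2)=0$. This proves (b).

For (c), take a maximal $2b$-separated subset $\{z_i\}$ of $\partial E\cap B_{5/4}$. By (b), each of the disjoint balls $B_b(z_i)$ contributes at least $cb^{n-s}$ to the interaction in (a). So there are at most $Cb^{s-n}$ of them. The balls $B_{3b}(z_i)$ cover $(B_1\cap\{d\le b\})\setminus E$, which therefore has measure at most $Cb^s$. If $c_1$ is small, (b) shows that $\{d<t\}$ and $\{d>t\}$ both have measure at least $c$ in $B_1$, for every $t\in(a,b)$. We conclude by the relative isoperimetric inequality and the coarea formula.
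\end{proof}

By (b) and Lebesgue's density theorem, a $\kappa$-minimizer in $\Omega$ satisfies $|\partial E\cap\Omega|=0$. Hence $d>0$ a.e.~in $\Omega\setminus E$, and every point of $\overline E\cap\Omega$ is a limit of interior points of $E$.

The second lemma does not involve minimality.

\begin{lemma}\label{semilem}
For any nonempty set $E$, any ball $B_r(z)$ and $0<h\le a$,
$$
|\{a<d<a+h\}\cap B_r(z)|\le Ch\left(r^{n-1}+\frac{r^n}a\right).
$$
\end{lemma}

\begin{proof}
The function $|x|^2-d(x)^2$ is convex, being a supremum of affine functions. Hence $-\int d\,\nabla d\cdot\nabla\zeta\le n\int\zeta$ for all Lipschitz $\zeta\ge0$ with compact support. Take $\zeta=\phi\min\{1,(a+h-d)_+/h\}$, where $\phi$ is a standard cut-off between $B_r(z)$ and $B_{2r}(z)$. This gives
$$
\frac ah\int_{\{a<d<a+h\}}\phi\le(a+h)\int|\nabla\phi|+n\int\phi,
$$
and the claim follows.
\end{proof}

\section{An improved Caccioppoli inequality for pairs of sets}\label{caccsec}

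We begin with the exchange of mass between several minimizers.

\begin{lemma}\label{exchlem}
Let $E_1,\dots,E_J$ and $F$ be $\kappa$-minimizers in $B_4$. Let $S\subseteq B_3\setminus F$ be covered by the sets $E_j$, and assume that $L(S,S^c)<+\infty$. Put
$$
S_j:=(S\cap E_j)\setminus\bigcup_{i<j}E_i,\qquad F_j:=F\cup\bigcup_{i<j}S_i,\qquad Z:=(F\cup S)^c.
$$
Then
\begin{equation}\label{exch}
\sum_jL(S_j,F_j\setminus E_j)\le\sum_jL(S_j,Z\cap E_j)+\kappa|S|.
\end{equation}
\end{lemma}

\begin{proof}
For $i<j$ we have $S_i\subseteq E_i$ and $S_j\subseteq E_i^c$, so $L(S_i,S_j)<+\infty$. All the terms below are therefore finite. Apply \eqref{sub} to $E_j$ and $S_j$. After decomposing $E_j^c$ and $E_j\setminus S_j$, it reads
$$
\sum_{i>j}L(S_j,S_i)+L(S_j,F_j\setminus E_j)+L(S_j,Z\setminus E_j)\le L(S_j,F_j\cap E_j)+L(S_j,Z\cap E_j)+\kappa|S_j|.
$$
Sum over $j$, and add the inequality $L(S,F)\le L(S,Z)+\kappa|S|$ given by \eqref{super}. Since $L$ is symmetric,
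$$
L(S,F)+\sum_j\sum_{i>j}L(S_j,S_i)=\sum_jL(S_j,F_j).
$$
Now split $F_j$ and $Z$ into their parts inside and outside $E_j$. The terms $L(S_j,F_j\cap E_j)$ and $L(S_j,Z\setminus E_j)$ cancel, and what remains is twice \eqref{exch}.
\end{proof}

In the rest of this section and in the next one, $\eps$ and $\rho$ are parameters such that
\begin{equation}\label{param}
0<\eps\le\frac18,\qquad\rho\ge8,\qquad\mbox{and either $\rho^{-s}\le\eps$ or $K$ satisfies \eqref{KBV}.}
\end{equation}
The last condition is used only to ensure that, for every measurable set $E$,
\begin{equation}\label{far}
\left|\int_{B_\rho^c}\big(\chi_E(y)-\chi_{E+v}(y)\big)K(x-y)\,dy\right|\le C\eps\quad\mbox{for }x\in B_3,\ |v|\le3\eps.
\end{equation}
If $\rho^{-s}\le\eps$, this follows from \eqref{Kell}. If \eqref{KBV} holds, the left-hand side is at most $\|g(\cdot+v)-g\|_{L^1}\le C|v|$, where $g:=K(x-\cdot)\chi_{B_\rho^c}$.

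We consider two $\eps$-minimizers $E$ and $F$ in $B_{2\rho}$ such that
\begin{equation}\label{nested}
|(E\setminus F)\cap B_4|=0\qquad\mbox{and}\qquad\int_{E\setminus F}\frac{dy}{|y|^{n+s}}\le\eps.
\end{equation}
The parts of the gap below and above the level $k\eps$ are represented by
$$
A(k,r):=\big(B_r\cap\{d<k\eps\}\big)\setminus F,\qquad G(k):=(F\setminus E)\setminus\big(B_\rho\cap\{d<k\eps\}\big).
$$

\begin{proposition}\label{caccprop}
Assume \eqref{param}, and let $E$ and $F$ be $\eps$-minimizers in $B_{2\rho}$ satisfying \eqref{nested}. Let $M\ge1$ be such that
\begin{equation}\label{layers}
|\{a<d<a+\eps\tau\}\cap B_\tau(z)|\le M\eps\tau^n\quad\mbox{for all }a\ge0,\ z\in B_\rho,\ 0<\tau\le\frac12.
\end{equation}
Then, for $1\le h<k\le3$ and $1\le r<R\le3$,
\begin{equation}\label{cacc}
L\big(A(h,r),G(k)\big)\le\frac{CM\eps}{(k-h)(R-r)^2}\,|A(k,R)|.
\end{equation}
Moreover,
\begin{equation}\label{cacc2}
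\sum_{i=1}^\infty2^{(n+s)i}\int_{B_2\cap\{0<d<2\eps\}}\ex(x,2^{-i})\,dx\le CM^2\eps^2.
\end{equation}
\end{proposition}

\begin{proof}
Set
$$
\ell:=\frac{3\eps}{R-r},\qquad f(x):=d(x)+\ell(|x|-r)_+,\qquad S^t:=\{f<t\}\setminus F\quad\mbox{for }t\in(h\eps,k\eps).
$$
Then $\ell\ge\eps$ and $A(h,r)\subseteq S^t\subseteq A(k,R)$. Since $f$ is Lipschitz, $\{f<t\}\subseteq B_3$ and $s<1$,
$$
\int_{h\eps}^{k\eps}L(\{f<t\},\{f\ge t\})\,dt\le\int_{B_3}\int_{\R^n}\min\{1,|f(x)-f(y)|\}K(x-y)\,dy\,dx<+\infty.
$$
Also $L(B_3\setminus F,F)<+\infty$. Hence $L(S^t,(S^t)^c)$ is finite for a.e.~$t$. We fix such a level $t$ and write $S:=S^t$.

\smallskip
\emph{Step 1: sweeping $S$ with translates of $E$.} Let $0<\delta<k\eps-t$. For each $x\in\overline S$ there is a vector $v$ such that $|v|<d(x)+\delta$ and $x-v$ is an interior point of $E$. Both conditions are open in $x$, so finitely many vectors suffice for all of $\overline S$. Call them $v_1,\dots,v_J$, ordered by increasing length, and note that $|v_j|<k\eps$.

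We apply Lemma~\ref{exchlem} with $E_j:=E+v_j$. Because of the ordering,
\begin{equation}\label{vj}
d(x)\le|v_j|<d(x)+\delta\quad\mbox{for }x\in S_j.
\end{equation}
Outside $B_\rho$ we have $F_j=F$ and $Z=F^c$, so that there
$$
\chi_{F_j\setminus E_j}-\chi_{Z\cap E_j}=\chi_{F\setminus E}-\chi_{E\setminus F}+(\chi_E-\chi_{E_j}).
$$
Inside $B_\rho$ we use $Z\cap E_j\subseteq(E\setminus F)\cup((Z\cap E_j)\setminus E)$. By \eqref{nested}, $L(S,E\setminus F)\le C\eps|S|$. Together with \eqref{far}, this turns \eqref{exch} into
\begin{equation}\label{exch2}
\sum_jL(S_j,H_j)\le\sum_jL\big(S_j,(B_\rho\cap Z\cap E_j)\setminus E\big)+C\eps|S|,
\end{equation}
where
$$
H_j:=\big((F_j\setminus E_j)\cap B_\rho\big)\cup\big((F\setminus E)\setminus B_\rho\big).
$$

If $x\in S_j$, then a.e.~$y\in(B_\rho\cap Z\cap E_j)\setminus E$ satisfies $f(y)\ge t$ and $0<d(y)<d(x)+\delta$. All these pairs $(x,y)$ lie in $S\times S^c$, where $K(x-y)$ is integrable. By dominated convergence,
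\begin{equation}\label{exch3}
\limsup_{\delta\to0}\sum_jL(S_j,H_j)\le I(t)+C\eps|A(k,R)|,
\end{equation}
where
$$
I(t):=\int_{S^t}\int_{B_\rho\cap\{f\ge t\}\cap\{0<d\le d(x)\}}K(x-y)\,dy\,dx.
$$

\smallskip
\emph{Step 2: the average of $I$.} If a pair $(x,y)$ contributes to $I(t)$, then
$$
f(x)<t\le f(y)\le f(x)+\ell|x-y|-\big(d(x)-d(y)\big).
$$
So each pair contributes for a set of levels $t$ of length at most $\ell|x-y|$. Moreover, $x\in A(k,R)$ and $y$ belongs to
$$
Y(x):=\big\{y\in B_\rho:\ d(y)>0,\ 0\le d(x)-d(y)<\ell|x-y|\big\}.
$$
We claim that $|Y(x)\cap B_\tau(x)|\le CM\ell\tau^n$ for every $\tau>0$. For $\tau\le1/2$, this set is covered, up to a null set, by at most $C\ell/\eps$ layers as in \eqref{layers}. For $\tau>1/2$, we use that $Y(x)\subseteq B_\rho\cap\{0<d<3\eps\}$, and we cover $B_\rho\cap B_\tau(x)$ by $C\tau^n$ balls of radius $1/2$ centered in $B_\rho$.

Summing over dyadic annuli, we get
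$$
\int_{Y(x)}\min\{1,|x-y|\}K(x-y)\,dy\le CM\ell.
$$
Since $\ell/((k-h)\eps)\ge1/2$, it follows that
\begin{equation}\label{average}
\begin{aligned}
\frac1{(k-h)\eps}\int_{h\eps}^{k\eps}I(t)\,dt&\le\int_{A(k,R)}\int_{Y(x)}\min\left\{1,\frac{\ell|x-y|}{(k-h)\eps}\right\}K(x-y)\,dy\,dx\\
&\le\frac{CM\eps}{(k-h)(R-r)^2}\,|A(k,R)|.
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: two lower bounds.} Since $E_j\subseteq\{d<k\eps\}$, we have $G(k)\subseteq H_j$ for all $j$. The left-hand side of \eqref{exch3} is therefore at least $L(A(h,r),G(k))$. Averaging in $t$ and using \eqref{average}, we obtain \eqref{cacc}.

For \eqref{cacc2} we take $F=E$, $h=2$, $k=3$, $r=5/2$ and $R=3$. Let $x\in B_2$ with $0<d(x)<2\eps$, and let $j$ be the index with $x\in S_j$. A point $y\in B_{1/2}(x)$ with $d(y)\le d(x)-\delta$ lies either in $E$ or in some $S_i$. In the second case \eqref{vj} gives $|v_i|<|v_j|$, so $i<j$. In both cases $y\in F_j$. Thus, for $\theta\le1/2$,
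$$
H_j\cap B_\theta(x)\supseteq\big(B_\theta(x)\cap\{d\le d(x)-\delta\}\big)\setminus(E+v_j).
$$
By \eqref{vj}, $v_j$ is within $\delta$ of a vector of length $d(x)$. Since translations are continuous in $L^1_{\rm loc}$, we deduce
$$
\liminf_{\delta\to0}|H_j\cap B_\theta(x)|\ge\ex(x,\theta).
$$
Now $K\ge c\sum_{i\ge1}2^{(n+s)i}\chi_{B_{2^{-i}}}$. By Fatou's lemma, the left-hand side of \eqref{cacc2} is at most $C$ times that of \eqref{exch3}. Finally, $|A(3,3)|\le CM\eps$ by \eqref{layers}, and we conclude with \eqref{average}.
\end{proof}

\section{De~Giorgi's method for pairs of sets}\label{DGsec}

\subsection{Volume of the layers}

We first show that \eqref{layers} always holds with a universal constant. As in \cite{CSV19}, the reason is that too much boundary in a ball creates more interaction than minimality allows.

\begin{proposition}\label{layerprop}
Assume \eqref{param}, and let $E$ be an $\eps$-minimizer in $\Omega$. Then
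$$
|\{a<d<a+\eps r\}\cap B_r(z)|\le C\eps r^n
$$
whenever $a\ge0$, $0<r\le1$ and $B_{2\rho r}(z)\subseteq\Omega$.
\end{proposition}

\begin{proof}
Let $M$ be the smallest constant $C\ge1$ for which the statement holds for this particular $E$ and $\eps$. It is finite, since the left-hand side is at most $|B_1|r^n$.

Fix an admissible ball and rescale it to $B_1$. The rescaled set, still called $E$, is an $\eps$-minimizer in $B_{2\rho}$. It satisfies \eqref{layers}, because $B_{2\rho\tau}(z)\subseteq B_{2\rho}$ for $z\in B_\rho$ and $\tau\le1/2$. Put
$$
U:=B_2\cap\{0<d<2\eps\},\qquad X:=|U|/\eps.
$$

We first estimate $X$. For $|v|\le2\eps$, the measures of $E$ and $E+v$ in a ball of radius $\theta$ differ by at most $C\eps\theta^{n-1}$. Hence, for $x\in U$,
$$
\ex(x,\theta)\ge|B_\theta(x)\cap\{0<d<d(x)\}|-C\eps\theta^{n-1}.
$$
Take $\theta=2^{-i}$ with $i\ge1$ and integrate over $U$. By symmetry in $x$ and $y$,
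\begin{align*}
\int_U\ex(x,\theta)\,dx&\ge\frac12\big|\{(x,y)\in U\times U:|x-y|<\theta\}\big|-C\eps\theta^{n-1}|U|\\
&\ge c\,\theta^n|U|^2-C\eps\theta^{n-1}|U|.
\end{align*}
In the last step we divided $B_2$ into $C\theta^{-n}$ pieces of diameter less than $\theta$ and used the Cauchy--Schwarz inequality. Comparison with \eqref{cacc2} gives $X^2\le CX/\theta+C\theta^sM^2$, so that
\begin{equation}\label{X}
X\le\frac C\theta+C\theta^{s/2}M.
\end{equation}

Next we check that
\begin{equation}\label{otherlayers}
|B_1\cap\{a<d<a+\eps\}|\le C\eps(1+X)\quad\mbox{for all }a\ge0.
\end{equation}
This is clear for $a\le\eps$, and it follows from Lemma~\ref{semilem} for $a\ge1/8$. For $\eps<a<1/8$, take a maximal $2a$-separated subset $\{z_i\}$ of $\partial E\cap B_{5/4}$. The balls $B_{4a}(z_i)$ cover the set in \eqref{otherlayers}. By Lemma~\ref{semilem}, the part of that set in each of them has measure at most $C\eps a^{n-1}$. On the other hand, the balls $B_a(z_i)$ are disjoint, and $|U\cap B_a(z_i)|\ge c\,\eps a^{n-1}$ by Lemma~\ref{denslem}(c) with $b=c_1\eps$. This proves \eqref{otherlayers}.

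The admissible ball was arbitrary, so \eqref{X} and \eqref{otherlayers} give $M\le C/\theta+C\theta^{s/2}M$. Choosing $\theta$ small and universal, we find $M\le C$.
\end{proof}

From now on, Proposition~\ref{caccprop} is used with $M$ universal.

\subsection{The growth lemma and the Harnack inequality}

As in \cite{Coz17}, the interaction term shows that the sublevel set is small. Here the same term also takes the place of the Sobolev inequality in the iteration.

\begin{lemma}\label{growthlem}
There is a universal constant $N$ with the following property. Assume \eqref{param}, and let $E$ and $F$ be $\eps$-minimizers in $B_{2\rho}$ satisfying \eqref{nested}. If
\begin{equation}\label{mass}
\int_{F\setminus E}\frac{dy}{(1+|y|)^{n+s}}\ge N\eps,
\end{equation}
then $d\ge\eps/2$ in $B_{1/2}\setminus F$.
\end{lemma}

\begin{proof}
For $i\ge0$, set $r_i:=1+2^{-i}$ and $Y_i:=|A(r_i,r_i)|/\eps$. We first show that $Y_0$ is small. By \eqref{layers}, the set $B_\rho\cap\{0<d<3\eps\}$ contributes at most $C\eps$ to the integral in \eqref{mass}. For $N$ large, it follows that
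$$
\int_{G(3)}K(x-y)\,dy\ge cN\eps\quad\mbox{for }x\in B_2.
$$
Apply \eqref{cacc} with $h=r=2$ and $k=R=3$. Since $|A(3,3)|\le C\eps$, we obtain
\begin{equation}\label{Y0}
Y_0\le C/N.
\end{equation}

Suppose now that there is a point $x_*\in B_{1/2}\setminus F$ with $d(x_*)<\eps/2$. Then $B_{\eps/2}(x_*)\setminus F\subseteq A(1,1)$. By Lemma~\ref{denslem}(b),
\begin{equation}\label{Ylow}
Y_i\ge c\,\eps^{n-1}\quad\mbox{for all }i.
\end{equation}
Define
$$
k_i:=\frac{r_i+r_{i+1}}2,\qquad\tau_i:=C_2\,(2^iY_i)^{\frac1{n-1}},
$$
where $C_2$ is a large universal constant. By \eqref{Ylow}, we can arrange that $2\eps\le c_1\tau_i$. Assume for the moment that
\begin{equation}\label{taui}
\tau_i\le2^{-i-2}.
\end{equation}

Almost every $x\in A(r_{i+1},r_{i+1})$ has $d(x)>0$, and hence lies within $2\eps$ of a point $z\in\partial E$. Then $B_{\tau_i}(z)\subseteq B_{2\tau_i}(x)\subseteq B_{r_i}$. If $C_2$ is large enough, Lemma~\ref{denslem}(c) gives
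$$
|\{k_i\eps<d<r_i\eps\}\cap B_{\tau_i}(z)|\ge c\,2^{-i}\eps\tau_i^{n-1}\ge2\eps Y_i.
$$
The part of this layer outside $F$ is contained in $A(r_i,r_i)$, which has measure $\eps Y_i$. The rest is contained in $G(k_i)$. Therefore
$$
\int_{G(k_i)}K(x-y)\,dy\ge c\,\tau_i^{-n-s}\eps Y_i\ge c\,2^{-i}\eps\,\tau_i^{-1-s}.
$$
Insert this in \eqref{cacc}, with $h=r=r_{i+1}$, $k=k_i$ and $R=r_i$. Writing $\gamma:=(1+s)/(n-1)$, we get
\begin{equation}\label{iter}
Y_{i+1}\le C\,16^i\tau_i^{1+s}Y_i\le C_3\,2^{(4+\gamma)i}\,Y_i^{1+\gamma}.
\end{equation}

Let $q:=2^{n+4/\gamma}$, and choose $\eta\in(0,(4C_2)^{1-n}]$ with $C_3\eta^\gamma\le1/q$. If $Y_i\le\eta q^{-i}$, then \eqref{taui} holds, and \eqref{iter} gives $Y_{i+1}\le\eta q^{-i-1}$. By \eqref{Y0}, we have $Y_0\le\eta$ for a large universal $N$. Hence $Y_i\to0$, which contradicts \eqref{Ylow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{harthm}]
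By scaling, assume that $x_0=0$ and $r=1$. Let $m$ be the left-hand side of \eqref{harnack}, which we may suppose positive. Put $\rho:=R/2$ and $\eps:=m/N$. Since $m\le C$, we can take $N$ so large that $\eps\le1/8$. If
$$
\eps\le\int_{E\setminus F}\frac{dy}{|y|^{n+s}}+\kappa+\rho^{-s},
$$
then \eqref{harnack} holds. Otherwise Lemma~\ref{growthlem} applies, and $\dist(E,B_{1/2}\setminus F)\ge m/(2N)$. Under \eqref{KBV}, the same argument works without the term $\rho^{-s}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, parts {\rm(a)} and {\rm(b)}]
For (a), assume that $x_0=0$ and $r=1$. Proposition~\ref{layerprop} applies for every $\eps\le1/8$, with $\rho=8$ under \eqref{KBV} and with $\rho=\eps^{-1/s}$ if $\Omega=\R^n$. So the functions $(1-d/\eps)_+$ have total variation at most $C$ in $B_1$. They converge to $\chi_E$ a.e.~in $B_1$ as $\eps\to0$, and (a) follows.

For (b), apply \eqref{harnack} at a common boundary point, letting $R\to+\infty$ if $\Omega=\R^n$. The right-hand side vanishes.
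\end{proof}

\section{Applications to regularity}\label{regsec}

\subsection{Flat boundaries}

The statement of the next result is modeled on \cite[Section~6]{CRS10}. Its proof uses Theorem~\ref{harthm} in place of the linearized equation.

\begin{proposition}\label{improveprop}
There are universal constants $\alpha\in(0,s)$ and $k_0\in\N$ with the following property. Let $E$ be a $1$-minimizer in $B_1$ with $0\in\partial E$, and let $k\ge k_0$. Suppose that for $i=0,\dots,k$ there are unit vectors $\nu_i$ such that
\begin{equation}\label{trap}
(E\triangle\Pi_{\nu_i})\cap B_{2^{-i}}\subseteq\big\{|x\cdot\nu_i|\le2^{-(1+\alpha)i}\big\}.
\end{equation}
Then \eqref{trap} also holds for $i=k+1$, with a suitable $\nu_{k+1}$.
\end{proposition}

\begin{proof}
The exponent $\alpha\le s/2$ will be fixed in Step~2, in terms of constants that do not depend on it. In this proof, $C'$ denotes constants that need not be universal but are independent of $k$.

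Suppose that the statement fails along a sequence $k\to+\infty$, with sets and kernels depending on $k$. Rotate so that $\nu_k=e_n$, and dilate by $2^k$. We obtain sets $E_k$ that are $2^{-ks}$-minimizers in $B_{2^k}$. Put $a_k:=2^{-k\alpha}$, so that $2^{-ks}=o(a_k)$.

Comparing \eqref{trap} at consecutive scales gives $|\nu_i-\nu_{i+1}|\le C2^{-\alpha i}$, and so $|\nu_i-e_n|\le C'2^{-\alpha i}$. It follows that
\begin{equation}\label{growth}
E_k\triangle\Pi\subseteq\big\{|x_n|\le C'a_k(1+|x|)^{1+\alpha}\big\}.
\end{equation}
Indeed, this is a consequence of \eqref{trap} inside $B_{2^k}$, and it is trivial outside.

Define the upper and lower heights
$$
u_k^+(x'):=\frac{\sup\{t\le1:(x',t)\in E_k\}}{a_k},\qquad u_k^-(x'):=\frac{\inf\{t\ge-1:(x',t)\notin E_k\}}{a_k}.
$$
On each compact set, for $k$ large, $u_k^-\le u_k^+$ and $|u_k^\pm|\le C'(1+|x'|)^{1+\alpha}$. By the sequential compactness of $\Gamma$-convergence, we may pass to a subsequence and find a lower semicontinuous $u^-$ and an upper semicontinuous $u^+$ such that
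$$
\liminf_ku_k^-(x_k')\ge u^-(x')\quad\mbox{and}\quad\limsup_ku_k^+(x_k')\le u^+(x')\quad\mbox{whenever }x'_k\to x'.
$$
Moreover, for every $x'$, each of $u^-(x')$ and $u^+(x')$ is attained as a limit along a suitable sequence $x_k'\to x'$. We have $u^-\le u^+$ and $|u^\pm|\le C'(1+|x'|)^{1+\alpha}$. Since $0\in\partial E_k$, also $u^-(0)\le0\le u^+(0)$.

We will compare $E_k$ with sets $D_k$ of two kinds.
\begin{enumerate}
\item[(I)] $D_k:=\Pi$. In this case we put $g:=0$.
\item[(II)] $D_k:=E_k-(h,0)$, for a fixed $h\in\R^{n-1}$. This choice is made only after we know that $u^+=u^-=:u$, and we put $g:=u(\cdot+h)$.
\end{enumerate}
In both cases $D_k$ satisfies \eqref{growth}, the function $g$ is continuous, and the upper and lower heights of $D_k$ converge to $g$ locally uniformly. For a fixed $z\in\R^{n-1}$, let
$$
\mu^+(r):=\max_{|x'-z|\le r}(u^+-g),\qquad\mu^-(r):=\min_{|x'-z|\le r}(u^--g),\qquad\omega:=\mu^+-\mu^-.
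$$

\smallskip
\emph{Step 1: an inequality for the oscillation.} We claim that, for a universal $\vartheta<1$,
\begin{equation}\label{osc}
\omega(r)\le\vartheta\,\overline\omega(16r)\quad\mbox{for all }r>0,\qquad\mbox{where }\overline\omega(r):=(1+s)\int_1^\infty\frac{\omega(\tau r)}{\tau^{2+s}}\,d\tau.
\end{equation}
Fix $\lambda^-<\mu^-(4r)$ and $\lambda^+>\mu^+(4r)$, and put $D_k^\pm:=D_k+a_k\lambda^\pm e_n$. For $k$ large, we have $D_k^-\subseteq E_k\subseteq D_k^+$ in the cylinder $Q:=B'_{4r}(z)\times(-4r,4r)$.

Apply Theorem~\ref{harthm}, with $x_0=(z,0)$ and $R=2^{k-1}$, to the pairs $(D_k^-,E_k)$ and $((D_k^+)^c,E_k^c)$. Add the two inequalities and multiply by $r^{1+s}/a_k$. We examine the terms as $k\to+\infty$.

The left-hand side is at least
$$
c\,r^{1-n}a_k^{-1}\big(|D_k^+\cap Q|-|D_k^-\cap Q|\big)\ge c\,(\lambda^+-\lambda^-).
$$
The terms involving $\kappa$ and $R^{-s}$ tend to zero.

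For the distance term, pick $x'$ at which $\mu^-(r/4)$ is attained. There are points outside $E_k$, converging to $(x',0)$, at height $a_k(u^-(x')+o(1))$. On the same vertical lines there are points of $D_k^-$ at height $a_k(g(x')+\lambda^-+o(1))$. Hence
$$
\limsup_ka_k^{-1}\dist\big(D_k^-,B_{r/2}(x_0)\setminus E_k\big)\le\mu^-(r/4)-\lambda^-.
$$
For the second pair, the corresponding bound is $\lambda^+-\mu^+(r/4)$.

Finally we consider the tail. By \eqref{growth}, for large $T$, the part of $D_k^-\setminus E_k$ outside $B_T$ contributes at most $C'a_kT^{\alpha-s}$. For $k$ large, the part inside $B_T$ lies over $\{|y'-z|\ge4r\}$. Its vertical sections have length at most $a_k(\lambda^-+g-u_k^-+o(1))_+$. Using Fatou's lemma and then letting $T\to+\infty$, we get
$$
\limsup_k\frac1{a_k}\int_{D_k^-\setminus E_k}\frac{dy}{|y-x_0|^{n+s}}\le\int_{|y'-z|\ge4r}\frac{\big(\lambda^--\mu^-(|y'-z|)\big)_+}{|y'-z|^{n+s}}\,dy'.
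$$
The second pair is treated in the same way.

Collect these estimates and let $\lambda^\pm\to\mu^\pm(4r)$. Since $\omega$ is nondecreasing and $\overline\omega$ is an average of it,
$$
\omega(r/4)\le\omega(4r)\le C\big[\omega(4r)-\omega(r/4)\big]+C\big[\overline\omega(4r)-\omega(4r)\big]=C\big[\overline\omega(4r)-\omega(r/4)\big].
$$
This is \eqref{osc}, with $\vartheta=C/(C+1)$.

\smallskip
\emph{Step 2: H\"older estimates.} Choose an irrational $\beta\in(0,1)$ so small that
$$
\vartheta':=\vartheta(1+s)\int_1^\infty(16\tau)^\beta\tau^{-2-s}\,d\tau<1,
$$
and fix $\alpha:=\min\{\beta,s\}/2$. We claim that, for all $H,R>0$,
\begin{equation}\label{holder}
\omega(r)\le H\Big(\frac rR\Big)^{1+\frac s2}\ \mbox{ for all }r\ge R\quad\Longrightarrow\quad\omega(r)\le CH\Big(\frac rR\Big)^\beta\ \mbox{ for all }r\le R.
\end{equation}
We may assume $H=R=1$. For $\eta>0$, let $X:=\sup_{r\le1}\omega(r)(r+\eta)^{-\beta}$, which is finite. Then $\omega(r)\le X(r+\eta)^\beta+r^{1+s/2}$ for all $r>0$. Inserting this in \eqref{osc}, we find
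$$
\omega(r)\le\vartheta'X(r+\eta)^\beta+Cr^{1+s/2}.
$$
Hence $X\le\vartheta'X+C$, and \eqref{holder} follows as $\eta\to0$.

In case (I), \eqref{holder} shows that $u^+=u^-$ at every point $z$. So $u:=u^\pm$ is continuous, $u(0)=0$, and $u_k^\pm\to u$ locally uniformly. Case (II) is now available. In that case $\omega(r)$ is the oscillation over $\overline{B'_r(z)}$ of the increment $\delta_hu:=u(\cdot+h)-u$.

\smallskip
\emph{Step 3: the limit is linear.} For $\gamma\in[0,1]$, consider the property
\begin{equation}\label{Pgamma}
|\delta_hu(z)|\le C'|h|^\gamma R^{1+\alpha-\gamma}\quad\mbox{for all }R\ge1\mbox{ and }|z|,|h|\le R.
\end{equation}
It holds for $\gamma=0$. If it holds for some $\gamma$, then \eqref{holder} gives
\begin{equation}\label{second}
|\delta_{h'}\delta_hu(z)|\le C'|h|^\gamma|h'|^\beta R^{1+\alpha-\gamma-\beta}\quad\mbox{for all }R\ge1\mbox{ and }|z|,|h|,|h'|\le R.
\end{equation}
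Given $h\ne0$, choose the integer $m\ge0$ with $R/2<2^m|h|\le R$, and write
$$
\delta_hu=2^{-m}\delta_{2^mh}u-\sum_{i=0}^{m-1}2^{-i-1}\delta_{2^ih}\delta_{2^ih}u.
$$
The first term is at most $C'|h|R^\alpha$, and the others are estimated by \eqref{second}. If $\gamma+\beta\ne1$, summing the geometric series gives \eqref{Pgamma} with exponent $\min\{\gamma+\beta,1\}$.

Since $\beta$ is irrational, we reach $\gamma=1$ in finitely many steps. We then let $R\to+\infty$ in \eqref{second}. As $\alpha<\beta$, all second differences of $u$ vanish. Thus $u(x')=\xi\cdot x'$ for some $\xi\in\R^{n-1}$.

Let $\nu$ be the unit vector in the direction of $(-a_k\xi,1)$. By the uniform convergence of $u_k^\pm$, the set $(E_k\triangle\Pi_\nu)\cap B_{1/2}$ lies within $o(a_k)$ of $\partial\Pi_\nu$. For $k$ large, this is \eqref{trap} with $i=k+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flatthm}]
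Take $2\delta_0:=2^{-(1+\alpha)k_0}$. For $x\in\partial E\cap B_1$, the set $E-x$ satisfies \eqref{trap} for $i\le k_0$, with $\nu_i=e_n$. By Proposition~\ref{improveprop}, it satisfies \eqref{trap} for all $i$. Since $|\nu_i-\nu_{i+1}|\le C2^{-\alpha i}$, the vectors $\nu_i$ converge to some $\nu(x)$, and $|\nu_i-\nu(x)|\le C2^{-\alpha i}$.

Comparing \eqref{trap} at two points $x,y\in\partial E\cap B_1$, at a scale comparable to $|x-y|$, we obtain
$$
|(y-x)\cdot\nu(x)|\le C|x-y|^{1+\alpha},\qquad|\nu(x)-\nu(y)|\le C|x-y|^\alpha.
$$
Moreover, $|\nu_i-e_n|\le C2^{-\alpha k_0}$ for all $i$. If $k_0$ was chosen large, \eqref{trap} then gives $|x_n-y_n|\le|x-y|/2$. By \eqref{flat}, every vertical segment of the cylinder meets $\partial E$. So $\partial E$ is a Lipschitz graph there, and the two estimates above give the $C^{1,\alpha}$ bound.
\end{proof}

\subsection{The singular set}

We say that $E$ is \emph{flat at $z\in\partial E$ at scale $\lambda$} if a rotation of $(E-z)/\lambda$ satisfies \eqref{flat}. The next lemma shows that lack of flatness produces a definite amount of excess.

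\begin{lemma}\label{excesslem}
There is a universal $c_*>0$ with the following property. Let $E$ be a $1$-minimizer in $B_4$ which is not flat at $0\in\partial E$ at scale $1$. Then
$$
\big|\big(B_4\cap\{d<t\}\big)\setminus(E+v)\big|\ge c_*t\quad\mbox{whenever }0<|v|=t\le c_*.
$$
\end{lemma}

\begin{proof}
Otherwise there are sets $E_k$, each with its own kernel, and vectors $v_k$ of length $t_k\to0$, for which the left-hand side is $o(t_k)$. By Lemma~\ref{denslem}(a), the functions $\chi_{E_k}$ are bounded in $W^{s,1}(B_3)$. Along a subsequence, $\chi_{E_k}\to\chi_{E_\infty}$ in $L^1(B_3)$ and $v_k/t_k\to\nu$.

Let $|w|<1$ and $0\le\phi\in C_c^\infty(B_3)$. The set $E_k+t_kw$ lies in the $t_k$-neighborhood of $E_k$, so
$$
\int_{E_k}\big(\phi(x+t_kw)-\phi(x+v_k)\big)\,dx=\int(\chi_{E_k+t_kw}-\chi_{E_k+v_k})\,\phi\,dx\le o(t_k).
$$
In the limit, $(w-\nu)\cdot\int_{E_\infty}\nabla\phi\le0$ for all $|w|<1$. Hence $\int_{E_\infty}\nabla\phi$ is a nonnegative multiple of $\nu$. This means that $\chi_{E_\infty}$ is a nonincreasing function of $x\cdot\nu$ in $B_3$.

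By Lemma~\ref{denslem}(b), both $E_\infty$ and its complement have positive measure in every ball centered at $0$. So $E_\infty=\Pi_\nu$ in $B_3$. By the same lemma, a point $x\in(E_k\triangle\Pi_\nu)\cap B_2$ with $|x\cdot\nu|>\delta_0$ would force $|(E_k\triangle\Pi_\nu)\cap B_3|\ge c\,\delta_0^n$. For $k$ large there is no such point. Thus $E_k$ is flat at $0$ at scale $1$, a contradiction.
\end{proof}

\begin{proposition}\label{countprop}
There is a universal constant $C_4$ such that, for every $I\in\N$, the following holds for some $\eps\in(0,1/8]$. Let $E$ be an $\eps$-minimizer in $B_{2\rho}$, with $\rho=\eps^{-1/s}$. Let $N_i$ be the largest cardinality of a $2^{-i}$-separated set of points of $\partial E\cap B_1$ at which $E$ is not flat at scale $2^{-i-3}$. Then
\begin{equation}\label{count}
\sum_{i=1}^IN_i\,2^{-(n-2-s)i}\le C_4.
\end{equation}
\end{proposition}

\begin{proof}
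Take $\eps:=2^{-I-4}\min\{c_1,c_*\}$. Let $1\le i\le I$ and $\theta:=2^{-i}$, and let $z$ be one of the $N_i$ points. By Lemma~\ref{denslem}(c),
$$
|B_{\theta/2}(z)\cap\{\eps<d<2\eps\}|\ge c\,\eps\theta^{n-1}.
$$
For $x$ in this set, $B_\theta(x)\supseteq B_{\theta/2}(z)$. So Lemma~\ref{excesslem}, applied at scale $\theta/8$, gives $\ex(x,\theta)\ge c\,\eps\theta^{n-1}$. The balls $B_{\theta/2}(z)$ are disjoint and contained in $B_2$. The $i$-th term of \eqref{cacc2} is therefore at least $c\,\eps^2N_i\,\theta^{n-2-s}$, and \eqref{count} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\Sigma$ be the set of points of $\partial E\cap\Omega$ near which $\partial E$ is not a $C^{1,\alpha}$ hypersurface. It is relatively closed. Fix $I\in\N$ and a compact set $\Omega'\subset\Omega$. There is $r_0>0$ such that $(E-z)/r$ satisfies the hypotheses of Proposition~\ref{countprop} for all $z\in\Omega'$ and $r\le r_0$. By Theorem~\ref{flatthm}, at its singular points in $B_1$ this set is not flat at any of the scales $2^{-i-3}$.

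If $n=2$, choose $I$ with $2^{sI}>C_4$. Then \eqref{count} forces $N_I=0$, so $\Sigma=\varnothing$.

If $n\ge3$, choose $I\ge4C_4$, and put
$$
\sigma:=\min\left\{\frac1I,\frac{1-s}2\right\},\qquad p:=n-2-s-\sigma>0.
$$
By \eqref{count}, for some $i\le I$ we have $N_i2^{-(n-2-s)i}\le1/4$, and hence $N_i2^{-pi}\le1/2$. So, for $z\in\Omega'$ and $r\le r_0$, the set $\Sigma\cap B_r(z)$ can be covered by balls centered in $\Sigma\cap B_r(z)$, of radii $r_j\le r/2$, with
$$
\sum_jr_j^p\le\frac{r^p}2.
$$
If $B_{2r}(z)\subseteq\Omega'$, this construction can be repeated indefinitely on the new balls. Hence $\Haus^p(\Sigma\cap B_r(z))=0$. Since $\Omega'$ is arbitrary, $\Haus^p(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, part {\rm(c)}]
Assume that $0\in\partial E$. Proposition~\ref{countprop} applies to every dilation of $E$, and it gives $N_I=0$ when $2^{sI}>C_4$. So $E$ is flat at $0$ at every scale $\lambda$. By Theorem~\ref{flatthm}, $\partial E$ is a single $C^{1,\alpha}$ graph in $B_{\lambda/2}$, and its unit normal satisfies $|\nu(x)-\nu(0)|\le C(|x|/\lambda)^\alpha$ there. Letting $\lambda\to+\infty$, we find that $\partial E$ is a line.
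\end{proof}

\end{document}
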